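\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\spn}{span}
\def\bE{\mathbb E}\def\bP{\mathbb P}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cK{\mathcal K}\def\cT{\mathcal T}
\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\sD{\mathscr D}\def\sH{\mathscr H}\def\sM{\mathscr M}\def\sV{\mathscr V}
\def\lla{\langle\!\langle}\def\rra{\rangle\!\rangle}

\begin{document}

\title{Linearized Euler equations and infinite thermal conductivity
for a generic deterministic anharmonic chain}
\author{Claude}
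\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a chain of identical particles on the line, with a nearest-neighbour
potential $V$, evolving by Newton's equations without noise. For a Baire generic
smooth $V$, at every temperature and tension, we prove that momentum, stretch and
energy are the only extensive conserved quantities. It follows that the
equilibrium fluctuations obey the linearized Euler equations in the hyperbolic
scaling, and that the Green--Kubo thermal conductivity is infinite. The potential
may be required to coincide with a Fermi--Pasta--Ulam--Tsingou potential on an
arbitrarily large bounded interval.
\end{abstract}

\section{Introduction}

The hydrodynamic description of a mechanical system rests on an ergodic
hypothesis: the infinite system should have no conserved quantities besides the
obvious ones. Near equilibrium the hypothesis has a precise form
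\cite[Part I, Ch.~7]{Spohn91}. Extensive observables form a Hilbert space, and
the conserved vectors of this space should be spanned by momentum, volume and
energy. This is what closes the linearized Euler equations.

The usual way to obtain such ergodicity is to add a conservative noise
\cite{OVY93,FFL94,EO14}. For deterministic dynamics, hydrodynamic equations are
known in exactly solvable or linear models, such as hard rods \cite{Spohn91} and
the disordered harmonic chain \cite{BHO19}, and for a harmonic chain driven by a
fast external chaotic field \cite{CLO}. The projection theorem of \cite{Doyon1}
expresses Euler-scale correlations through the space of all conserved vectors,
but does not identify that space. Classification results such as \cite{Gur92}
concern stationary states that are assumed to be Gibbsian for a regular
potential.

In this article we treat the chain with Hamiltonian
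\begin{equation}\label{eq:H}
  \sum_i\Big[\frac{p_i^2}2+V(q_i-q_{i-1})\Big],\qquad p_i,q_i\in\bR .
\end{equation}
Olla and Xu \cite{OX} added to \eqref{eq:H} a noise acting on positions and
velocities. They proved that the equilibrium fluctuations then follow the
linearized Euler equations, and conjectured the same for the deterministic
nonlinear chain. A second conjecture, supported by many simulations and by
fluctuating hydrodynamics \cite{LLP,Spohn14}, is that the thermal conductivity of
\eqref{eq:H} is infinite. It has been proved for harmonic \cite{BBO09,JKO15} and
exponential \cite{BG14} interactions with noise.

We prove both statements for the deterministic dynamics \eqref{eq:H} and a
generic smooth potential. Generic is meant in the sense of Baire, as in the
theorem of Oxtoby and Ulam \cite{OU41}. The potential is one fixed function of
one variable. It depends neither on the length of the chain nor on the
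temperature and tension. The main step is Theorem \ref{thm:ergodic}, which
establishes the ergodic hypothesis in the form described above.

The idea is that a change of $V$ in a remote interval can play the role of a
noise. We place there many narrow wells. A bond caught in a well vibrates
rapidly, and we call it a clock. If its two neighbouring bonds lie where $V$ is
piecewise linear, the clock is exactly decoupled from the chain, except at
isolated collisions. We choose the period of the clock to be an independent
random quantity in each narrow band of energy. Every collision moves the clock to
a band whose period has not yet been observed, so that its phase at the next
encounter is uniform. This remains true however sensitive the rest of the chain
is, which matters because the Gibbs measure also produces clusters of trapped
bonds whose motion we cannot analyse. A commutator argument then carries the
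effect of the rare clocks to the whole chain.

Several ingredients are adapted from earlier work. Lemma \ref{lem:static} is a
linear version of the argument of \cite{FFL94}, with the rotations of
\cite{BBO09}. Commutators are propagated along the chain as in \cite{EPR99}. The
joint use of forward and backward martingales goes back to \cite{LZ88}, and
Section \ref{sec:finite} is in the spirit of Sinai's cluster dynamics
\cite{Sinai72}. Lower bounds on transport coefficients by quadratic, almost
conserved quantities are due to Prosen \cite{Prosen14} and Doyon \cite{Doyon2}.

The potentials that we construct are far from convex at large stretch, and the
method gives no rate of convergence. The problem remains open for any prescribed
nonlinear potential, for instance a quartic polynomial, and for the uniformly
convex class of \cite{OX}. We do not treat the nonlinear Euler equations.

\section{The microscopic model}\label{sec:model}

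Fix $a>0$ and $b\in\bR$, and let
$$
  \sV=\{V\in C^\infty(\bR):\ V(r)\ge ar^2-b\ \text{ for all } r\},
$$
with the topology of locally uniform convergence of all derivatives. If
$V_0\in\sV$ and $V_0''\ne0$ a.e.\ on $[-\rho,\rho]$, let $\sV(V_0,\rho)$ be the
set of $V\in\sV$ equal to $V_0$ on $[-\rho,\rho]$. These spaces are completely
metrizable. A property is \emph{generic} if it holds on a dense $G_\delta$ subset
of $\sV$, and on a dense $G_\delta$ subset of each $\sV(V_0,\rho)$.

Put $r_i=q_i-q_{i-1}$, $e_i=p_i^2/2+V(r_i)$ and $w_i=(p_i,r_i,e_i)$. Bond $i$
joins particles $i-1$ and $i$. As in \cite{OX}, one end of the chain is fixed and
a constant tension $\tau$ acts on the other:
\begin{equation}\label{eq:newton}
  \dot r_i=p_i-p_{i-1},\qquad \dot p_i=V'(r_{i+1})-V'(r_i),\qquad 1\le i\le N,
\end{equation}
with the conventions $p_0=0$ and $V'(r_{N+1})=\tau$. Solutions are global because
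$\sum(e_i-\tau r_i)$ is conserved. For
$\lambda=(\beta,\tau)\in(0,\infty)\times\bR$, the product measure with one-site
density proportional to $e^{-\beta(e_i-\tau r_i)}$ is invariant. We start from it
and write $\bE$ for the expectation.

Let $\langle\cdot\rangle$ be the expectation under the same product measure on
$\bZ$, let $\|\cdot\|_q$ be its $L^q$ norm, and let $\theta_i$ be the shift. Set
$\bar w=\langle w_0\rangle$. The space $\sH=\sH_{V,\lambda}$ of \emph{extensive
observables} is the completion of the local $L^2$ functions, modulo null vectors,
for
$$
  \lla f,g\rra=\sum_{i\in\bZ}\Cov(f,\theta_ig),\qquad \|f\|^2=\lla f,f\rra .
$$
If $f$ depends on $n$ consecutive sites, then
\begin{equation}\label{eq:range}
  \|f\|^2\le 2n\Var f .
\end{equation}

The variables of the \emph{window} $[m,n]$ are
$(r_m,p_m,r_{m+1},\dots,p_{n-1},r_n)$. Let $\sD$ be the span of the smooth,
compactly supported functions of the variables of some window. It is dense in
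$\sH$. The Liouville operator is
$$
  \cA=\cA_V=\sum_i\Big[(p_i-p_{i-1})\partial_{r_i}
  +\big(V'(r_{i+1})-V'(r_i)\big)\partial_{p_i}\Big].
$$
For $f\in\sD$, the function $\cA f$ involves $V'$ only on a compact set. Its mean
vanishes in every Gibbs measure, also in those with nonzero mean velocity.
Differentiating in the three parameters shows that $p_0,r_0,e_0$ are orthogonal
to $\cA\sD$. An \emph{extensive conserved quantity} is any vector of $\sH$
orthogonal to $\cA\sD$. No smoothness or decay is required of it.

\section{Euler system and main results}\label{sec:results}

\begin{thm}\label{thm:ergodic}
For generic $V$, and for every $\lambda$,
\begin{equation}\label{eq:erg}
  \sH=\spn\{p_0,r_0,e_0\}\oplus\overline{\cA\sD}.
\end{equation}
\end{thm}

Let $\boldsymbol\tau(r,e)$ be the tension of the Gibbs measure with mean stretch
$r$ and mean energy $e$. The Euler flux is
$F(p,r,e)=(\boldsymbol\tau,p,\boldsymbol\tau p)$, with $\boldsymbol\tau$
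evaluated at $(r,e-p^2/2)$. Write $\tau_r,\tau_e$ for the partial derivatives of
$\boldsymbol\tau$ at equilibrium. The linearized system for
$\tilde w=(\tilde p,\tilde r,\tilde e)$ on $[0,1]$ is
\begin{equation}\label{eq:euler}
  \partial_t\tilde w=A\,\partial_x\tilde w,\qquad
  A=F'(\bar w)=\begin{pmatrix}0&\tau_r&\tau_e\\1&0&0\\ \tau&0&0\end{pmatrix},
\end{equation}
with $\tilde p=0$ at $x=0$ and $\tau_r\tilde r+\tau_e\tilde e=0$ at $x=1$. The
sound speed satisfies $c_s^2=\tau_r+\tau\tau_e>0$, by strict concavity of the
entropy \cite[Sec.~2]{OX}. The dual system is
\begin{equation}\label{eq:dual}
  \partial_tH=A^T\partial_xH,\qquad H_1(t,0)=0,\qquad H_2(t,1)+\tau H_3(t,1)=0 .
\end{equation}
The fluctuation field is
$$
  Y_N(t,H)=\frac1{\sqrt N}\sum_{i=1}^NH\Big(\frac iN\Big)\cdot\big(w_i(Nt)-\bar w\big).
$$

\begin{thm}\label{thm:euler}
Suppose that $V\in\sV$ and $\lambda$ satisfy \eqref{eq:erg}. Then, for every
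smooth solution $H$ of \eqref{eq:dual} and every $t>0$,
$$
  \lim_{N\to\infty}\bE\big|Y_N(t,H(t))-Y_N(0,H(0))\big|^2=0 .
$$
\end{thm}

System \eqref{eq:dual} is solved by Fourier series \cite[Sec.~3]{OX}, and the
values $H(t)$ of its smooth solutions are dense in $L^2$. Together with the
central limit theorem at time zero, Theorem \ref{thm:euler} therefore shows that
the finite-dimensional distributions of $Y_N$ converge to those of the stationary
Gaussian solution of \eqref{eq:euler}.

The integrated heat current and the Green--Kubo conductivity at frequency $\nu>0$
are
$$
  \mathcal J_N(t)=\int_0^t\sum_{i=1}^Np_{i-1}\big(V'(r_i)-\tau\big)\,ds,\qquad
  \kappa_N(\nu)=\frac{\beta^2\nu^2}{2N}\int_0^\infty e^{-\nu t}\,\bE\,\mathcal J_N(t)^2\,dt .
$$
The convective part $\tau p$ has been subtracted. If $V'$ is square integrable,
$\kappa_N(\nu)$ is $\beta^2$ times the Laplace transform of the current
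autocorrelation per particle. We shall see that it is finite for every $V\in\sV$.

\begin{thm}\label{thm:kappa}
Suppose that $V\in\sV$ and $\lambda$ satisfy \eqref{eq:erg}. Then
$$
  \lim_{\nu\downarrow0}\ \liminf_{N\to\infty}\ \kappa_N(\nu)=\infty .
$$
\end{thm}

Thus, for generic $V$, both conclusions hold at all temperatures and tensions.
Theorems \ref{thm:euler} and \ref{thm:kappa} are proved in Section
\ref{sec:fluct}. Theorem \ref{thm:ergodic} is proved in Section \ref{sec:BG},
up to a proposition that occupies Sections \ref{sec:potential}--\ref{sec:finite}.

\section{Equilibrium fluctuation and conductivity}\label{sec:fluct}

We have $\dot w_i=j_{i+1}-j_i$, where
$j_i=(V'(r_i)-\tau,\ p_{i-1},\ p_{i-1}V'(r_i))$. Since $V'$ need not be
integrable, we first change the current by a time derivative. Fix
$\chi\in C_c^\infty(\bR)$ with $0\le\chi\le1$, $\chi\not\equiv0$, and put
$$
  \pi_{i,k}=\prod_{l=i}^k\big(1-\chi(r_l)\big),\qquad \pi_{i,i-1}=1,\qquad
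  G_i=\sum_{k\ge i}\pi_{i,k}w_k .
$$
Summation by parts gives
\begin{equation}\label{eq:jtilde}
  \tilde\jmath_i:=j_i+\cA G_i
  =\sum_{k\ge i}\Big[\pi_{i,k-1}\chi(r_k)\,j_k+(\cA\pi_{i,k})\,w_k\Big].
\end{equation}
Both $G_i$ and $\tilde\jmath_i$ are \emph{quasi-local}: they are sums of local
terms whose $L^q$ norms decay exponentially with the range, for every $q<\infty$.
In the finite chain the sums stop at $k=N$, and $\tilde\jmath_i$ contains the
extra term $\pi_{i,N}j_{N+1}$, where $j_{N+1}=(0,p_N,\tau p_N)$. These changes are
exponentially small in the distance to the boundary, and we keep the same
notation.

In a Gibbs measure in which $w_0$ has mean $w'$, the mean of $\tilde\jmath_0$ is
$F(w')-F(\bar w)$. This is clear if $V''$ is bounded. The general case follows
because the mean of the right side of \eqref{eq:jtilde} is continuous in
$V\in\sV$. Differentiating in $w'$, we see that the projection of
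$\tilde\jmath_0$ on $\spn\{p_0,r_0,e_0\}$ is $Aw_0$. By \eqref{eq:erg}, for every
$\eta>0$ there is $f\in\sD^3$ such that
\begin{equation}\label{eq:BG}
  \tilde\jmath_0=A(w_0-\bar w)+\cA f+\varrho,\qquad \|\varrho\|\le\eta ,
\end{equation}
where $\varrho$ is centred and quasi-local.

\begin{proof}[Proof of Theorem \ref{thm:euler}]
Let $\nabla_iH=N[H(i/N)-H((i-1)/N)]$. The boundary conditions in \eqref{eq:dual}
give $H(s,0)\cdot j_1=H(s,1)\cdot j_{N+1}=0$. Hence
$$
  Y_N(t,H(t))-Y_N(0,H(0))
  =\int_0^t\Big[Y_N(s,\partial_sH)-\frac1{\sqrt N}\sum_{i=1}^N\nabla_iH\cdot j_i(Ns)\Big]ds .
$$
Insert \eqref{eq:jtilde}, and then \eqref{eq:BG} at all sites except a bounded
number near the ends. The terms $\cA G_i$ and $\cA\theta_if$ are time
derivatives. After an integration by parts in $s$ they contribute $o(1)$ in
$L^2$. The term $A(w_i-\bar w)$ cancels $Y_N(s,\partial_sH)$ up to $o(1)$. By
stationarity, the $L^2$ norm of the term containing $\varrho$ has upper limit at
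most $C\eta$. Now let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kappa}]
For a centred $L^2$ function $g$ of the finite chain, with spectral measure $m_g$,
put
$$
  |g|_\nu^2=\frac{\nu^2}2\int_0^\infty e^{-\nu t}\,\bE\Big(\int_0^tg\,ds\Big)^2dt
  =\int\frac{\nu}{\nu^2+x^2}\,m_g(dx).
$$
By the Cauchy--Schwarz inequality, for $Q$ in the domain of the generator,
\begin{equation}\label{eq:CS}
  \Cov(g,Q)^2\le|g|_\nu^2\,\big(\nu\Var Q+\nu^{-1}\bE\,\dot Q^2\big).
\end{equation}
Let $\hat\jmath_i=(0,-\tau,1)\cdot\tilde\jmath_i$ and $g=\sum_i\hat\jmath_i$. By
\eqref{eq:jtilde}, the $L^2$ norm of $\int_0^tg\,ds-\mathcal J_N(t)$ is at most
$C\sqrt N$, uniformly in $t$. So $\sqrt{\kappa_N(\nu)}$ differs from
$\beta N^{-1/2}|g|_\nu$ by at most $C\sqrt\nu$.

Define the corrected densities
$$
  \hat w_i=w_i-\bar w+(G_{i+1}-G_i)-(\theta_{i+1}f-\theta_if),\qquad
  P_i=(1,0,0)\cdot\hat w_i,\qquad T_i=(0,\tau_r,\tau_e)\cdot\hat w_i .
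$$
By \eqref{eq:BG}, $\cA P_i=T'_{i+1}-T'_i$ and $\cA T_i=c_s^2(P'_{i+1}-P'_i)$, where
$P',T'$ are centred and quasi-local, and $\|P'-P\|+\|T'-T\|\le C\eta$. Take an
even $\phi\in C_c^\infty(\bR)$ with $\phi(0)=1$, write $\phi_k=\phi(k/n)$, and let
$Q=\sum_k\phi_kP_0T_k$. In $\sH$,
$$
  \cA Q=\sum_k(\phi_{k+1}-\phi_k)T'_0T_k-c_s^2\sum_k(\phi_k-\phi_{k-1})P_0P'_k .
$$
Cumulants of quasi-local functions are summable. Thus, for centred quasi-local
$f_1,f_2$ and $\psi\in C_c(\bR)$,
$$
  \lim_{n\to\infty}\frac1n\Big\|\sum_k\psi(k/n)f_1\,\theta_kf_2\Big\|^2
  =\|f_1\|^2\|f_2\|^2\!\int\psi^2+\lla f_1,f_2\rra^2\!\int\psi(x)\psi(-x)\,dx .
$$
For the odd function $\psi=\phi'$, the right side is a multiple of the Gram
determinant of $f_1,f_2$. Therefore $\|Q\|^2\le Cn$ and
$\|\cA Q\|^2\le C\eta^2/n$ for large $n$, with $C$ independent of $\eta$.

Moreover $\lla\hat\jmath_0,Q\rra$ converges to the sum over $i,k$ of the third
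cumulants of $\hat\jmath_0,P_i,T_k$. Gradient terms drop out of this sum. It is
therefore the mixed second derivative of the mean of $\hat\jmath_0$ when the
measure is tilted by $\sum p_i$ and by $\sum(\tau_rr_i+\tau_ee_i)$. That mean is
the mean velocity times the change of tension, so the limit is
$\beta^{-1}\|\tau_rr_0+\tau_ee_0\|^2>0$.

Apply \eqref{eq:CS} to the sum of $\theta_iQ$ over $\sqrt N\le i\le N-\sqrt N$,
with $n=\eta/\nu$. Let $N\to\infty$ and then $\nu\to0$. We find
$\liminf_\nu\liminf_N\kappa_N(\nu)\ge c/\eta$, and $\eta$ is arbitrary.
\end{proof}

\section{Boltzmann--Gibbs principle}\label{sec:BG}

In this section $U\in\sV$ has bounded second derivative. We state three results,
deduce Theorem \ref{thm:ergodic} from them, and then prove the first two. Let
$$
  \cY_i=(p_i-p_{i+1})\partial_{p_{i-1}}+(p_{i+1}-p_{i-1})\partial_{p_i}
  +(p_{i-1}-p_i)\partial_{p_{i+1}},
$$
and let $\cY\sD$ be the span of the functions $\cY_ig$, where the window of
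$g\in\sD$ contains $p_{i-1},p_i,p_{i+1}$.

\begin{lem}\label{lem:static}
The space $\spn\{p_0,r_0,e_0\}+\cA_U\sD+\cY\sD$ is dense in $\sH_{U,\lambda}$.
\end{lem}

We next describe an auxiliary chain in which some bonds are rigid. Let
$$
  I_b=(R,R+1),\qquad I_c=(R+1,R+2),
$$
and suppose that $U$ is constant on $I_c$. Bond $i$ is \emph{locked} if
$r_i\in I_c$. A \emph{body} is a maximal run of particles joined by locked bonds.
Its mass is the number of its particles, and its velocity is their mean velocity.

Take a window $[m,n]\supset[0,4]$ and a set $S\subset\{m+1,\dots,n-1\}$ with
$S\cap[0,4]=\{2\}$. Let $\mathbf 1_S$ be the indicator that the locked bonds among
$m-1,\dots,n+1$ are exactly those in $S$. Particles $1$ and $2$ then form a body,
the \emph{clock}. We set
$$
  v=\frac{p_1+p_2}2,\qquad \xi=\frac{p_1-p_2}2,\qquad E=\xi^2,\qquad u=v-p_0 .
$$
The \emph{coarse variables} are the lengths $s_k$ of the unlocked bonds of the
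window, the velocities of the bodies between them, and $E$. We number the unlocked
bonds consecutively, with $s_0=r_1$ and $s_1=r_3$. The body to the right of $s_k$
has mass $m_k$ and velocity $v_k$. Let $\sD_*$ be the span, over all windows and
all $S$, of the functions $\mathbf 1_S\varphi$, where $\varphi$ is a smooth
function of the coarse variables with compact support in
\begin{equation}\label{eq:dom}
  s_k\notin\bar I_c\cup\{R\},\quad r_0,r_4\notin[R,R+2],\quad r_1,r_3\in I_b,\quad
  0<\sqrt E<\min(v-p_0,\ p_3-v).
\end{equation}
The factor $\mathbf 1_S$ is never differentiated, and we omit it. Put
$u_k=v_k-v_{k-1}$ and
$$
  D_k=m_k^{-1}\partial_{v_k}-m_{k-1}^{-1}\partial_{v_{k-1}},\qquad
  \cA_*=\sum_k\big[u_k\partial_{s_k}-U'(s_k)D_k\big],\qquad
  \cX_k=D_k-u_k\partial_E .
$$
At the two ends of the window, $u_k$ involves the outer velocities $p_{m-1}$ and
$p_n$. The field $\cX_k$ applies an impulse along bond $k$ and takes the required
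energy from the clock. Let
$$
  \sM=\spn\big\{\cA_*\varphi,\ \sqrt E\,\cX_0\varphi,\ \sqrt E\,\cX_1\varphi:\ \varphi\in\sD_*\big\}.
$$

\begin{prop}\label{prop:bracket}
Suppose that $U''\ne0$ a.e.\ outside $I_c$. If $\cY_ig\in\cY\sD$ and all bonds of
the window of $g$ are smaller than $R$ on its support, then $\cY_ig$ belongs to
the closure of $\sM$ in $\sH_{U,\lambda}$.
\end{prop}

\begin{prop}\label{prop:realize}
Suppose that $U$ is constant on $I_c$, and also on an interval
$I_f\subset(R+3,\infty)$. Let $\sM_0\subset\sM$ be finite and let $\Lambda$ be a
compact set of parameters. There are smooth potentials $V_n\ge U-1$, equal to $U$
outside $[R-1,R+3]$ and converging to $U$ in measure, such that
$$
  \lim_{n\to\infty}\ \sup_{\lambda\in\Lambda}\
  \dist_{\sH_{V_n,\lambda}}(\phi,\cA_{V_n}\sD)=0,\qquad\phi\in\sM_0 .
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
For $f_0\in\sD$, $\eta>0$ and compact $\Lambda$, let $O$ be the set of $V$ such
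that for every $\lambda\in\Lambda$ there are $\alpha\in\bR^3$ and $f\in\sD$ with
$\|f_0-\alpha\cdot w_0-\cA_Vf\|<\eta$. For fixed $\alpha,f$ this norm is jointly
continuous in $(V,\lambda)$, by dominated convergence. Hence $O$ is open. Countably
many choices of $(f_0,\eta,\Lambda)$ suffice for \eqref{eq:erg}, so we only have
to show that $O$ is dense.

Start from any potential. Interpolate it to $(a+1)r^2$ far from the origin. Then
add a small multiple of a nonnegative smooth function whose second derivative is
bounded and positive. In $\sV(V_0,\rho)$ we take this function to be zero on
$[-\rho,\rho]$, with positive second derivative elsewhere. For all but countably
many multiples, the resulting $U$ satisfies $U''\ne0$ a.e. All further changes
take place arbitrarily far from the origin, so they are arbitrarily small in our
topology.

By Lemma \ref{lem:static} and compactness, there is a finite list of triples
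$(\alpha,f,\phi)$, with $\phi\in\cY\sD$, such that for each $\lambda\in\Lambda$
one of them satisfies
\begin{equation}\label{eq:list}
  \|f_0-\alpha\cdot w_0-\cA f-\phi\|<\eta/2 .
\end{equation}
This property persists under small changes of $U$. Choose $R$ so large that $R-1$
lies beyond the supports of all functions in the list. Make $U$ constant on $I_c$,
keeping $U''\ne0$ a.e.\ elsewhere and $U\ge ar^2-b+1$ on $[R-1,\infty)$. By
Proposition \ref{prop:bracket} and compactness, we obtain a new finite list with
$\phi\in\sM$. Next make $U$ constant on an interval $I_f$, so remote that the
functions $\phi$ are unchanged and \eqref{eq:list} persists.

Finally take the potentials $V_n$ of Proposition \ref{prop:realize}. We have
$\cA_{V_n}f=\cA_Uf$, and the norms in \eqref{eq:list} converge uniformly on
$\Lambda$ by dominated convergence. So $V_n\in O$ for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:static}]
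Let $\ell$ be a continuous linear functional on $\sH$ that vanishes on
$\cA\sD+\cY\sD$. On the functions of a window of length $n$ it is represented by a
centred function $q$, and $\|q\|_2^2\le Cn$ by \eqref{eq:range}. We have
$\cY_iq=0$ in the sense of distributions. The $\cY_i$ generate the rotations of the
hyperplane $\sum p_i=0$. Hence $q$ depends on the momenta only through $\sum p_i$
and $\sum p_i^2$, and is symmetric in them.

Let $g$ be a product of at least two centred functions of distinct coordinates, at
least one of which is a momentum. By translations and by permutations of the
momenta, we obtain at least $cn^2$ orthogonal copies of $g$ in the window, and
$\ell$ has the same value on all of them. Bessel's inequality gives $\ell(g)=0$ as
$n\to\infty$. Thus $q=\sum_i\phi(p_i)+q'$, where $q'$ depends only on the bonds.
Applying $\partial_{p_{i-1}}^2\partial_{p_i}$ to $\cY_iq=0$ gives $\phi'''=0$. After
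subtracting from $\ell$ a combination of $\lla p_0,\cdot\rra$ and
$\lla e_0,\cdot\rra$, we may assume that $q$ depends only on the bonds.

Let $\varphi$ be a smooth compactly supported function of the bonds of the window.
By truncation in the momenta, $\ell(\cA(p_i\varphi))=0$, that is,
$$
  \big\langle q\,\big[(U'(r_{i+1})-U'(r_i))\varphi
  +\beta^{-1}(\partial_{r_i}-\partial_{r_{i+1}})\varphi\big]\big\rangle=0 .
$$
This says that $(\partial_{r_i}-\partial_{r_{i+1}})q=0$. So $q$ is a function of
$\sum r_i$. The same counting argument gives $q=\sum_i\psi(r_i)$, and then $\psi$
is affine. Hence the original functional is represented by a vector of
$\spn\{p_0,r_0,e_0\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bracket}]
Let $\ell_0$ be a continuous functional vanishing on $\sM$, and put
$\ell(\varphi)=\ell_0(\sqrt E\varphi)$. Since $\cA_*E=0$,
$$
  \ell(\cA_*\varphi)=\ell(\cX_0\varphi)=\ell(\cX_1\varphi)=0,\qquad\varphi\in\sD_* .
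$$

We need a remark on enlarging windows. Fix a window $[m,n]$ and a set $S$. There
are functions $\Xi_l$ of the outside variables such that, for every $\varphi$ with
this window and set, $\Xi_l\varphi\in\sD_*$ and $\Xi_l\varphi\to p_{m-1}\varphi$ in
$\sH$. Indeed, decompose according to the largest $m'<m$ such that the bonds $m'-1$
and $m'$ are unlocked, and according to the locked bonds in between. The terms with
$m'<m-l$ have exponentially small total norm. Cut off each remaining term smoothly
in its new coarse variables. The same holds for $p_n\varphi$.

Consequently, let $Z$ be a vector field in the variables of a window, and suppose
that $\ell(Z\varphi)=0$ for this window and all its enlargements. Then also
$\ell(Z\cA_*\varphi)=0$, and so $\ell([Z,\cA_*]\varphi)=0$.

The matrix $\alpha_{kl}=D_ku_l$ is constant, symmetric and tridiagonal, with
$\alpha_{k,k-1}\ne0$. A direct computation gives
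\begin{equation}\label{eq:brackets}
  \cT_k:=[\cX_k,\cA_*]=\sum_l\alpha_{kl}\big(\partial_{s_l}-U'(s_l)\partial_E\big),
  \qquad[\cT_k,\cA_*]=-\sum_l\alpha_{kl}\,U''(s_l)\,\cX_l .
\end{equation}
We claim that $\ell(\cX_k\varphi)=0$ whenever $k\le1$ and $s_k$ is not an end bond
of the window of $\varphi$. This holds for $k=1,0$. If it holds for $k+1$ and $k$,
then \eqref{eq:brackets} gives $\ell(U''(s_{k-1})\cX_{k-1}\varphi)=0$, because
functions of the lengths commute with every $\cX_l$. Replace $\varphi$ by
$\varphi\,U''/((U'')^2+\eta)$, with $U''$ evaluated at $s_{k-1}$, and let
$\eta\to0$. This proves the claim for $k-1$.

If $s_k,s_{k+1}$ join three bodies of mass one, centred at particle $i$, then
$$
  \cX_k(u_{k+1}\varphi)-\cX_{k+1}(u_k\varphi)=\cY_i\varphi .
$$
Fix a nonzero $\varphi_0\ge0$ in $\sD_*$ with window $[0,4]$, and put
$\mu=\sqrt E\varphi_0$. Place $g$ far to the left of this window, and decompose and
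cut off in the remaining variables as above. We obtain
$\ell_0(\cY_ig\cdot\theta_d\mu)=0$ for all $d\ge d_0$. Both $\cY_ig$ and
$\mu-\langle\mu\rangle$ are centred and local, so by independence
$$
  \Big\|\frac1n\sum_{d=d_0+1}^{d_0+n}\cY_ig\cdot\big(\theta_d\mu-\langle\mu\rangle\big)\Big\|^2\le\frac Cn .
$$
Since $\langle\mu\rangle>0$, it follows that $\ell_0(\cY_ig)=0$.
\end{proof}

\section{Construction of the potential}\label{sec:potential}

We now prove Proposition \ref{prop:realize}. After subtracting a constant we assume
that $U=0$ on $I_c$. The potential $V$ depends on parameters
$h,M,\varepsilon,K,\sigma,\delta$, with $1/h$, $K$ and $1/\delta$ integers. The
\emph{inner limit} is
$$
  \delta\to0,\quad\text{then }\sigma\to0,\quad\text{then }K\to\infty,\quad
  \text{then }\varepsilon\to0,\quad\text{then }M\to\infty ,
$$
with upper limits understood at each stage. The \emph{full limit} is the inner
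limit followed by $h\to0$. Fix a smooth $\vartheta$, equal to $1$ on $[0,1/2]$ and
to $0$ on $[1,\infty)$, with $\vartheta'<0$ in between.

\smallskip\noindent
(a) Outside $[R,R+2]$ let $V=(1-\vartheta)U+\vartheta M$, with $\vartheta$
evaluated at $M\dist(r,[R,R+2])$.

\smallskip\noindent
(b) The \emph{grid} is $(R+h\bZ)\cap\bar I_b$. Take the piecewise linear
interpolation of $U$ on $R+h\bZ$, and the function that counts the interior grid
points to the left of $r$. Convolve both with an even smooth kernel that is
positive exactly on $(-\sigma\delta,\sigma\delta)$, and call the results $U_h$ and
$\Sigma$. On $I_b$ let
$$
  V=(1-\vartheta)(U_h+h^2\Sigma)+\vartheta M,
$$
with $\vartheta$ evaluated at $\dist(r,\partial I_b)/(\sigma\delta)$. Thus $V'$ is
locally constant at distance more than $\sigma\delta$ from the grid, and
\begin{equation}\label{eq:stair}
  \Sigma'\ge0,\qquad|h\Sigma(r)-(r-R)|\le2h\quad\text{on }I_b .
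\end{equation}

\noindent
(c) Divide $I_c$ into \emph{wells} of length $\delta$. In each well use the rescaled
coordinate $y\in[0,1]$, and let $V=W(y)$, where
\begin{equation}\label{eq:well}
\begin{aligned}
  W(y)={}&M\vartheta\Big(\frac y\sigma\Big)+M\vartheta\Big(\frac{4(1-y)}\sigma\Big)
  +\chi_\sigma(y)W_\varepsilon(y)\\
  &+\sum_{k=1}^K\frac{kM}K\,\mathsf b\Big(\frac{8K(y-1+\sigma)}\sigma-4k+2-\omega_k\Big).
\end{aligned}
\end{equation}
Here $W_\varepsilon(y)=\varepsilon\sin^2(y/\varepsilon^2)$. The cutoff
$\chi_\sigma$ takes values in $[0,1]$, equals $1$ on $[3\sigma,1-3\sigma]$ and
vanishes outside $[2\sigma,1-2\sigma]$. The smooth bump $\mathsf b\ge0$ has support
$[-1,1]$, maximum $1$, and a single critical point in $(-1,1)$. The numbers
$\omega_k$ are uniform on $[0,1]$ and independent over $k$ and over the wells.

\smallskip
The $K$ bumps have disjoint supports in the \emph{zone} $[1-\sigma,1]$. We call the
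numbers $kM/K$ \emph{thresholds}. A clock whose energy lies in the $k$th
\emph{band} $((k-1)M/K,kM/K)$ passes over the first $k-1$ bumps and turns back at
the $k$th.

The potential $V$ is smooth, has bounded second derivative, and satisfies
$V\ge U-1$ for small $h$ and large $M$. In the full limit it tends to $U$ in
measure, uniformly in $\omega$. The randomness of $\omega$ serves only to find a
good realization.

We work with the dynamics on a ring of $N$ sites, which preserves every product
Gibbs measure. Write $\bE^\omega$ for the stationary expectation at given $\omega$,
and $\bE$ for its average over $\omega$. For a local function $\phi$ put
$$
  X_{N,t}(\phi)=\frac1{t\sqrt N}\int_0^t\sum_i\theta_i\phi\,ds .
$$
The next lemma is proved in Section \ref{sec:finite}.

\begin{lem}\label{lem:finite}
Let $\phi\in L^4$ be local, and suppose that
$\bE^\omega|\int_0^1\phi\,ds|^4\le L^4$ on all rings large enough to contain its
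range. For integers $t\ge1$, for $N\ge N_0$ a power of $2$, and for
$\lambda\in\Lambda$,
$$
  \dist(\phi,\cA_V\sD)\le\big(\bE^\omega X_{N,t}(\phi)^2\big)^{1/2}+\frac{CL}N .
$$
The constants $C,N_0$ depend only on $t$, $U$, $\Lambda$ and the range of $\phi$.
\end{lem}

For fixed $N$, the total energy is at most $M/2$ with probability tending to one in
the inner limit. We then say that the ring is \emph{sealed}. In a sealed ring with
$M$ large, no bond reaches a point where $V=M$. So no bond enters or leaves $I_b$ or
any of the wells.

Let $\sD_*^\pm=\sD_*+\sgn(\xi)\sD_*$, viewed as a space of functions of $\xi$ and
the other coarse variables. For such a function, $\psi^V$ denotes its value when
$\xi$ is replaced by $\sgn(\xi)\sqrt{\xi^2+V(r_2)}$. In other words, $E$ now means
the true energy $\xi^2+V(r_2)$ of the clock. We use the same notation for elements
of $\sM$. By \eqref{eq:range}, $\|\psi^V-\psi\|\to0$ in the inner limit, uniformly
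in $\omega$ and $\lambda\in\Lambda$.

A \emph{crossing} at site $i$ is a maximal time interval during which $r_{i+1}$ is
within $\sigma\delta$ of an interior grid point. Let $Z_t^-(\psi)$ be the sum, over
all sites $i$ and their crossings in $[0,t]$, of $\theta_i\psi^V$ at the beginning
of the crossing. Let $Z_t^+(\psi)$ be the same sum with the values at the end. The
following lemma is the core of the proof. It is proved in Section
\ref{sec:collisions}.

\begin{lem}\label{lem:mart}
Fix $\psi\in\sD_*^\pm$, a small $h$, and $N,t,\lambda$. The following holds in the
inner limit, with $C$ independent of $h,N,t$ and of $\lambda\in\Lambda$.

{\rm(i)} Outside an event of probability $o(1)$, the number of crossings that meet
the support of $\theta_i\psi^V$ is bounded by a variable of mean at most $CNt/h$.
During each of them, shifted to site $0$, we have $V(r_2)\le\varepsilon$, and the
forces on $\xi$ and on the bodies, other than $h^2\Sigma'(r_1)$, have total impulse
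$o(1)$. The lengths change by $o(1)$.

{\rm(ii)} If $(u+\xi)\psi$ is odd in $\xi$, then for every $L<\infty$
$$
  \limsup\ \bE\big[\min\big(Z_t^\pm(\psi)^2,L\big)\big]\le CNt/h .
$$
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:realize}]
We show that, for each generator $\phi$ of $\sM$,
$\sup_{\Lambda}\dist(\phi^V,\cA_V\sD)\to0$ in probability in the full limit. A
diagonal choice of the parameters and of $\omega$ then gives $V_n$.

\smallskip\noindent
\emph{Step 1: averaging over $\omega$.}
Fix $N,t$, and let $X=X_{N,t}(\cdot)$ be one of the variables considered below. All
of them have $\bE^\omega X^4$ uniformly bounded. We claim that
$\sup_\Lambda|\bE^\omega X^2-\bE X^2|\to0$ in probability in the inner limit. The
derivative of $\bE^\omega X^2$ in $\lambda$ is a covariance with a combination of
the components of $\sum w_i$, so it is uniformly bounded. Hence it suffices to fix
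$\lambda$, and we may also truncate $X$. The zones have total length $\sigma$.
Therefore the initial law is within $O(\sigma)$, in total variation, of a law that
does not depend on $\omega$. In a sealed ring, $X$ depends only on the $\omega$'s of
the occupied wells. Two independent initial configurations occupy a common well
with probability $O(\delta)$. So the variance of $\bE^\omega X^2$ tends to zero,
which proves the claim. When applying Lemma \ref{lem:finite}, it is thus enough to
bound $\bE X^2$ for each $\lambda$.

\smallskip\noindent
\emph{Step 2: the functions $\cA_*\varphi$.}
The velocity of a particle differs from that of its body by a linear combination of
the $\dot r_i$ of the locked bonds of that body. Also
$\dot E=\frac12\dot r_2(V'(r_1)+V'(r_3))$. Hence, in a sealed ring,
\begin{equation}\label{eq:ddt}
  \frac d{ds}\varphi^V=(\cA_*\varphi)^V+\mathcal R+\sum_{i\in S}\dot r_i\,\varphi_i^V,
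  \qquad\varphi_i\in\sD_* .
\end{equation}
Here $\mathcal R$ is a combination of the differences $V'(s_k)-U'(s_k)$, with
bounded coefficients supported away from $R$ and $\bar I_c$. Since
$|U_h'-U'|\le Ch$ and $\int h^2\Sigma'\le h$, stationarity gives
$\bE|\mathcal R|\le Ch$. In particular, the total variation in time of $\varphi^V$
on the sealed event has bounded mean. This applies also to each $\varphi_i^V$. A
locked bond moves by at most $\delta$, so after an integration by parts the last
sum in \eqref{eq:ddt} contributes $O(\delta)$ in mean.

It follows that $t\sqrt NX_{N,t}((\cA_*\varphi)^V)$ equals the increment of
$\sum_i\theta_i\varphi^V$ over $[0,t]$, up to an error that tends to zero in
probability in the full limit. The increment has $L^2$ norm at most $C\sqrt N$. As
fourth moments are bounded, $\limsup\bE X_{N,t}^2\le C/t^2$. Apply Lemma
\ref{lem:finite} with $t$ large and then $N$ large.

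\smallskip\noindent
\emph{Step 3: a function carried by the steps.}
By reflection of the chain, it remains to treat $\sqrt E\cX_0\varphi$. Put
$$
  \psi=\sgn(\xi)(u-\xi)\varphi,\qquad\phi=(\partial_{p_0}-\partial_{p_1})\psi,
  \qquad\Phi=h\Sigma'(r_1)\,\phi^V .
$$
Then $(u+\xi)\psi$ is odd in $\xi$. Since
$\partial_{p_1}-\partial_{p_0}=D_0+\frac12\partial_\xi$ and $D_0u=\frac32$,
$$
  \phi=-\sgn(\xi)\big[\varphi+(u-\xi)(D_0\varphi+\xi\,\partial_E\varphi)\big].
$$
The even part of $\phi$ in $\xi$ is therefore $\phi_e=\sqrt E\,\cX_0\varphi$.

We check that $\Phi$ satisfies the hypothesis of Lemma \ref{lem:finite}, with $L$
independent of all parameters. Choose a smooth $\zeta\ge0$ of
$(r_0,p_0,r_1,v,E,r_3,p_3,r_4)$, compactly supported in \eqref{eq:dom}, with
$\zeta\ge|\phi|$. Let $\zeta^V$ include the factor $\mathbf 1\{r_2\in I_c\}$. It is
smooth along every trajectory, sealed or not, because $r_2$ can enter or leave $I_c$
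only when $E\ge M$. On its support $\dot r_1=u+\xi\ge u-\sqrt E\ge c>0$. By
\eqref{eq:stair} and integration by parts,
$$
  \int_0^1|\Phi|\,ds\le C\int_0^1\zeta^V\,d\big(h\Sigma(r_1)\big)
  \le C+Ch\int_0^1\Big|\frac{d\zeta^V}{ds}\Big|\,ds .
$$
For a suitable cutoff $\chi\ge0$, compactly supported in
$(\bR\setminus[R,R+2])\times I_b$,
$$
  \Big|\frac{d\zeta^V}{ds}\Big|\le C\big[1+|p_{-1}|+|p_4|
  +h^2\Sigma'(r_1)\chi(r_0,r_1)+h^2\Sigma'(r_3)\chi(r_4,r_3)\big].
$$
Newton's equation for particle $0$ gives
$h^2\Sigma'(r_1)\chi=\frac d{ds}(p_0\chi)-p_0\dot\chi+O(1)$. The term with $r_3$ is
treated in the same way, using particle $3$. The momenta are Gaussian, so the bound
on the fourth moment follows.

\smallskip\noindent
\emph{Step 4: long time averages of $\Phi$.}
Fix $h$. The force of the step contributes
$h^2\Sigma'(r_1)(\partial_{p_0}-\partial_{p_1})$ to the Liouville operator. By Lemma
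\ref{lem:mart}(i), in probability in the inner limit,
$$
  Z_t^+(\psi)-Z_t^-(\psi)=h\int_0^t\sum_i\theta_i\Phi\,ds+o(1).
$$
Lemma \ref{lem:mart}(ii) and Step 3 give
$\limsup\bE X_{N,t}(\Phi)^2\le C/(h^3t)$. Apply Lemma \ref{lem:finite} with $t$
large, depending on $h$, and then $N$ large. For every small $h$ we obtain
$\sup_\Lambda\dist(\Phi,\cA_V\sD)\to0$ in probability in the inner limit.

\smallskip\noindent
\emph{Step 5: comparison of $\Phi$ with $\phi_e^V$.}
Now take $t=1$ and fix $N$. Write $\phi=(u+\xi)(\varphi'+\psi')$ with
$\varphi'=\phi_e/u\in\sD_*$. Then $(u+\xi)\psi'$ is odd. By Lemma \ref{lem:mart}(i),
$$
  \int_0^1\Phi\,ds=\int_0^1(\varphi'+\psi')^V\,d\big(h\Sigma(r_1)\big)+o(1).
$$
During a crossing $\psi'^V$ changes by $O(h^2)$. Summed over the sites, the part
with $\psi'$ is therefore $hZ_1^-(\psi')$, plus $O(h^3)$ per crossing. By Lemma
\ref{lem:mart} it tends to zero in probability in the full limit.

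For the part with $\varphi'$, let $y$ be the well coordinate of $r_2$, and note that
$\frac d{ds}(r_1+\delta y/2)=u$. By \eqref{eq:stair} and integration by parts, this
part equals $\int_0^1u\,\varphi'^Vds=\int_0^1\phi_e^Vds$, up to $O(h)$ times one plus
the total variation of $\varphi'^V$. The latter has bounded mean by Step 2.

Thus $X_{N,1}(\Phi-\phi_e^V)\to0$ in probability in the full limit, and in $L^2$ by
Step 3. Since $N$ is arbitrary, Lemma \ref{lem:finite} gives
$\sup_\Lambda\dist(\Phi-\phi_e^V,\cA_V\sD)\to0$ in probability. Together with Step
4, this completes the proof.
\end{proof}

\section{Randomness of the collisions}\label{sec:collisions}

This section proves Lemma \ref{lem:mart}. Throughout, $h,N,t,\lambda$ are fixed. We
may assume that the ring is sealed and that no two bonds occupy the same well.

Site $0$ is \emph{active} if $r_0,r_4\notin[R,R+2]$, $r_1,r_3\in I_b$ and
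$r_2\in I_c$. The same definition applies to the other sites after a shift. The
property does not change in time. For an active site $0$, let $y$ be the well
coordinate of $r_2$, and put
$$
  \bar r_1=r_1+\delta y/2,\qquad\bar r_3=r_3+\delta y/2 .
$$
Their time derivatives are $v-p_0$ and $p_3-v$. A \emph{contact} is a maximal time
interval during which one of $\bar r_1,\bar r_3$ is within $\delta$ of a grid point.
A \emph{collision} is a maximal time interval during which one of $r_1,r_3$ is within
$\sigma\delta$ of a grid point. Every collision lies inside a contact. We describe
contacts of $\bar r_1$; those of $\bar r_3$ are their mirror images.

The \emph{datum} of a contact is $(y,\xi,u)$ at its beginning, together with the
information whether the grid point is interior or an endpoint. The mean number of
passages of a stationary flow through a hypersurface is given by the flux of the
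invariant measure. Hence the mean number of contacts in the ring that begin in
$[0,t]$, with datum in a set $\mathcal E$, is at most
\begin{equation}\label{eq:flux}
  \frac{CNt}h\int_{\mathcal E}e^{-c(\xi^2+u^2)}\,dy\,d\xi\,du .
\end{equation}
We call the integral the \emph{weight} of $\mathcal E$. For the same reason, with
probability $1-o(1)$ no contact begins while another bond of the ring is within
$\delta^{1/4}$ of the grid, and no contact is in progress at time $0$ or $t$.

Consider a contact at the grid point $g$, with all other bonds away from the grid.
Put $X=(\bar r_1-g)/\delta$ and measure time in units of $\delta$. Then
\begin{equation}\label{eq:scaled}
\begin{aligned}
  \dot X&=u,&\dot u&=-\tfrac32\Psi'(X-y/2)+O(\delta),\\
  \dot y&=-2\xi,\qquad&\dot\xi&=W'(y)-\tfrac12\Psi'(X-y/2)+O(\delta),
\end{aligned}
\end{equation}
where $\Psi$ is a step of height $h^2$, or a wall, of width $O(\sigma)$.

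We compare \eqref{eq:scaled} with the following \emph{billiard}. The point $(X,y)$
moves in the potential $W_\varepsilon(y)$ and is reflected at $y=0$ and $y=1$. When
it hits the line $X=y/2$, the quantity $u-3\xi$ is unchanged and $z=u+\xi$ becomes
$\Gamma(z)$. Here $\Gamma(z)=\sgn(z)\sqrt{z^2\pm4h^2}$ if the step is passed, and
$\Gamma(z)=-z$ otherwise. In both cases $\Gamma'\ne1$. A trajectory starts on
$|X|=1$ and is followed until it leaves $|X|\le1$. It has at least one hit. Let $E_0$
be the initial value of $\xi^2+W_\varepsilon(y)$, and $E_j$ its value after the $j$th
hit. The \emph{flat billiard} is the one with $W_\varepsilon$ replaced by $0$.

\begin{lem}\label{lem:billiard}
For every $\eta>0$ there is a compact set $\cK_0$ of data, and for all small
$\varepsilon$ there is a compact $\cK\subset\cK_0$ whose complement has weight at
most $\eta$, such that the following holds for data in $\cK$.

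{\rm(i)} The number of hits is bounded, and $|u|,|\xi|$ stay bounded away from zero,
uniformly in $\varepsilon$. The sequence of hits and reflections is that of the flat
billiard.

{\rm(ii)} For $0\le i<j$, the derivative of $E_j-E_i$ with respect to the initial
value of $y$, at fixed $u,E_0,\sgn\xi$, does not vanish.

{\rm(iii)} Let $M$ be large, and let all $E_j$ be at distance at least $K^{-2}/2$
from the thresholds. As $\delta\to0$ and then $\sigma\to0$, the contact converges to
the billiard trajectory, uniformly in the datum and in $\omega$. Each hit corresponds
to one collision. This collision has scaled duration $O(\sigma)$, and $y$ stays away
from $0$ and $1$ during it.
\end{lem}

\begin{proof}
In the flat billiard, the map from one event (entrance, reflection, hit or exit) to
the next is injective and preserves the flux measure. This measure is finite at
bounded energy, and the successive images of the entrance data are disjoint. Hence
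almost every trajectory exits after finitely many events and avoids any given null
set. We exclude simultaneous events, and the values $u=0$, $\xi=0$, $z=0$ and
$|z|=2h$. The remaining data form an open set of full measure. Choose $\cK_0$ in it,
with complement of weight at most $\eta/2$. Between hits, $u$ and
$\xi^2+W_\varepsilon$ are constant, and $0\le W_\varepsilon\le\varepsilon$. So for
small $\varepsilon$ the trajectories from $\cK_0$ are uniformly close to the flat
ones. This gives (i).

The set $\{|W_\varepsilon'|<\varepsilon^{-1/2}\}$ has length $O(\varepsilon^{1/2})$.
By invariance of the flux, the data in $\cK_0$ with a hit in this set have weight
$O(\varepsilon^{1/2})$. Remove them to obtain $\cK$.

We follow the variation in (ii) along the trajectory. Implicit constants depend on
$\cK_0$ and $h$, but not on $\varepsilon$. The energy $u^2/3+\xi^2+W_\varepsilon$ is
not varied, so $2\xi\,d\xi=-W_\varepsilon'\,dy-\frac23u\,du$. At a hit,
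$u^+=u+\frac34(\Gamma(z)-z)$, and therefore
\begin{equation}\label{eq:kick}
  du^+=O(1)\,du-\frac{3(\Gamma'(z)-1)}{8\xi}\,W_\varepsilon'(y)\,dy .
\end{equation}
Between consecutive hits at $y$ and $y'$ we have $uT=(y'-y)/2$. The flight time $T$
is the integral of $|dy|/(2|\xi|)$ along the path. At fixed energy it increases with
$|u|$. Let $\xi,\xi'$ be the values at the two ends of the flight. Differentiation
gives
\begin{equation}\label{eq:twist}
  \frac{u+\xi'}{2\xi'}\,dy'=\frac{u+\xi}{2\xi}\,dy+(T+u\,\partial_uT)\,du,
  \qquad T+u\,\partial_uT\ge T>0 .
\end{equation}
The same calculation for the first flight, where $du=0$, shows that $dy\ne0$ at the
first hit. Suppose that $dy\ne0$ and $|du|\le C|dy|$ just before a hit. By
\eqref{eq:kick}, $|du^+|\ge c\,\varepsilon^{-1/2}(|dy|+|du|)$. By \eqref{eq:twist},
$|dy'|$ is comparable with $|du^+|$. So the supposition holds at the next hit. Since
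$dE_j=-\frac23u\,du$ after the $j$th hit, $|dE_j|>|dE_i|$ for $i<j$ when
$\varepsilon$ is small. This proves (ii).

For (iii), outside layers of width $O(\sigma)$ the two motions obey the same
equations up to $O(\delta)$. Inside a layer, one coordinate, $y$ or $X-y/2$, moves in
a one-dimensional potential of width $O(\sigma)$, up to a force bounded independently
of $\sigma$. Its energy stays away from the critical values of that potential. (In
the layers where $\chi_\sigma$ varies, it exceeds the maximum $\varepsilon$.) So the
passage takes time $O(\sigma)$ and follows the rule of the billiard up to
$O(\sigma)$. There is a bounded number of passages, all of them transversal.
\end{proof}

We record two consequences. By (ii) and compactness, for fixed $u,E_0,\sgn\xi$ and
every interval $I$,
\begin{equation}\label{eq:noatom}
  \big|\{y:\ \text{the datum is in }\cK,\ E_j-E_i\in I\}\big|\le C_{\cK}|I| ,
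\end{equation}
where $C_\cK$ does not depend on $K$. Next, consider the flat billiard with
$|u|>|\xi|$, and let $(y,\sgn\xi)$ be uniform at the entrance. The flux is $|u|\,dy$
at the entrance and $|u+\xi|\,dy$ on the line. So at the first hit
\begin{equation}\label{eq:sign}
  \bP(\sgn\xi=\pm1)=\frac{u\pm|\xi|}{2u}.
\end{equation}

The forces on the clock tilt its well slightly, so that its period depends weakly on
all the bumps that it passes. The next lemma deals with this.

\begin{lem}\label{lem:adaptive}
Let $\omega$ be uniform on $[0,1]^K$. Suppose that numbers
$a_j=\omega_{k_j}+g_j(\omega)$ are observed successively, where $k_j$ and $g_j$
depend measurably on $a_1,\dots,a_{j-1}$, the $k_j$ are distinct, and
$\|g_j\|_{C^1(\bR^K)}\le\eta$. Then $(a_j)$ is within $C_K\eta$ of an independent
uniform sequence in total variation.
\end{lem}

\begin{proof}
Complete the sequence to $K$ observations, with $g_j=0$ for the added ones. We may
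assume that $\eta$ is small. Given $a_1,\dots,a_{j-1}$, the contraction principle
expresses $\omega_{k_1},\dots,\omega_{k_{j-1}}$ as $C^1$ functions of the other
coordinates, with derivatives $O(\eta)$. Replacing $\omega_{k_j}$ by $a_j$ is then a
one-dimensional change of variable with Jacobian $1+O(\eta)$. By Fubini's theorem,
$\omega\mapsto a$ is a bijection of $\bR^K$ that maps Lebesgue measure to a measure
with density $1+O(\eta)$. It moves each coordinate by at most $\eta$, and the claim
follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mart}]
The stationary process is invariant under reversal of time and velocities. This
exchanges $Z^+$ and $Z^-$. So it suffices to treat $Z^-$, allowing $u$ to have either
sign, with $|u|\ge|\xi|+c$ on the support of $\psi$.

By \eqref{eq:flux} we may restrict attention to the first $n$ contacts of each active
site, and let $n\to\infty$ at the very end. Before that, and after the inner limit, we
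let $\eta\to0$ in Lemma \ref{lem:billiard}. We include this limit in the symbol
$o(1)$. As in Step 1 above, we may take the initial configuration independent of
$\omega$. With probability $1-o(1)$, initially no bond is within $\delta^{1/4}$ of the
grid, and each active clock is outside its zone, with energy at least $\eta$ and at
distance at least $K^{-2}$ from the thresholds.

Call a contact of an active site \emph{good} if the following three conditions hold.
\begin{itemize}
\item Its datum is in $\cK$, and at its beginning no other bond is within
$\delta^{1/4}$ of the grid.
\item Its billiard energies $E_j$, $j\ge1$, are at distance at least $K^{-2}$ from the
thresholds.
\item They are at distance more than $2M/K$ from each other, from the initial energy
of this clock, and from the billiard energies of its earlier contacts.
\end{itemize}

\noindent
\emph{Revealing the well.}
Fix an active site, say $0$. Reveal the initial configuration, and the $\omega$'s of
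all wells except the one containing $r_2$. Between collisions of this clock,
$V'(r_1)$ and $V'(r_3)$ are constant. The system then splits exactly into two parts.
The \emph{exterior} consists of $v,\bar r_1,\bar r_3$ and the variables of all other
particles and bonds. It obeys a closed equation that involves only revealed data. The
pair $(y,\xi)$ moves in the potential $W$ plus a constant force, which is $O(\delta)$
in the scaled variables. Its motion outside the zone depends on the hidden $\omega$
only through one number, the scaled duration $\Theta$ of a visit to the zone.

At time $0$, and at the end of each collision, we ask for the current value of
$\Theta$. We stop at the beginning of the first contact that is not good. By Lemma
\ref{lem:billiard}(iii), no collision of a good contact overlaps a visit to the zone.
By induction, the answers therefore determine the exterior exactly, and they determine
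$(y,\xi)$ whenever $y$ is outside the zone. In particular each question is determined
by the earlier answers.

Suppose that the clock enters the zone with energy $E$ in the $k$th band. If the
constant force is zero, translating one of the first $k-1$ bumps does not change
$\Theta$, while translating the $k$th lengthens the free path. By smooth dependence on
the force,
$$
  \Theta=\Theta_0(E)+\frac\sigma{8K\sqrt E}\big(\omega_k+g(\omega)\big),
  \qquad\|g\|_{C^1}=O(\delta).
$$
This is uniform for $E$ away from the thresholds and $\omega$ near the unit cube, and
we cut $g$ off elsewhere. For good contacts, all our questions concern different
bands. By Lemma \ref{lem:adaptive}, at a cost $o(1)$ we may assume that the numbers
$\omega_k+g(\omega)$ so obtained are independent and uniform.

\smallskip\noindent
\emph{The phase at the next contact.}
Consider the question asked at time $0$, or the one asked after the last collision of
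a good contact. By Lemma \ref{lem:billiard}(iii), the datum of the contact already
tells us which collision is the last. Condition on everything known before the answer.
The motion of the exterior up to the next contact is then known, and so is the time
$\Delta$ until that contact. We have $\Delta\ge\sqrt\delta$. Indeed, the bond that has
just collided leaves its grid point with speed bounded below and bounded acceleration,
and every other distance to be covered is at least of order $\delta^{1/4}$.

Meanwhile the clock is periodic, with scaled period $T=T_0+\Theta$. The time $T_0$
spent outside the zone is known. At the next contact, the scaled time since the last
exit from the zone is $D\bmod T$, where $D\ge\delta^{-1/2}$ is known. The period $T$ is
uniform on an interval whose length is bounded below independently of $\delta$. Split
this interval according to the value of $\lfloor D/T\rfloor$. The two extreme pieces
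have probability $O(1/D)$. On each other piece, $D\bmod T$ is an affine function of $T$
whose range is $[0,T_0+O(\sigma)]$ and contains $[0,T_0]$. Outside a time $O(\sigma)$,
the speed $|\dot y|$ is constant up to $O(\varepsilon)$. We conclude:
\begin{equation}\label{eq:uniform}
\begin{gathered}
  \text{conditionally, $(y,\sgn\xi)$ at the next contact is uniform}\\
  \text{up to $o(1)$ in total variation.}
\end{gathered}
\end{equation}
Under the same conditioning $u$ is known, and $E_0$ is known up to $O(\delta)$.

By \eqref{eq:uniform} and \eqref{eq:noatom}, the probability that the next contact has
its datum in $\cK$ but violates one of the conditions on the energies is at most
$C/K+o(1)$. Here $C$ depends on $n,M,\cK$, but not on $K$. With \eqref{eq:flux}, this
shows that the first $n$ contacts of all active sites are good with probability
$1-o(1)$.

\smallskip\noindent
\emph{Conclusion.}
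Suppose that a crossing in a good contact meets the support of $\psi^V$. Then
$|u|\ge|\xi|+c$, and the crossing changes the velocities by $O(h^2)$. For small $h$,
the motion of $r_1$ is therefore monotone throughout the contact, and this crossing is
its only collision. The forces on the bodies due to other bonds are bounded
independently of $\sigma$ and $\delta$. Part (i) now follows from Lemma
\ref{lem:billiard}(iii) and \eqref{eq:flux}.

For (ii), index the contacts by $\alpha=(\text{site},\text{ number}\le n)$. Let
$\zeta_\alpha$ be the contribution of contact $\alpha$ to $Z_t^-(\psi)$ if it is good
and occurs before time $t$, and zero otherwise. Up to $o(1)$, this contribution is the
value of $\psi$ at the exterior variables at the beginning of the contact and at
$\xi=\pm\sqrt{E_0}$, where the sign is that at the first hit. (It is zero for contacts
of $\bar r_3$ and for contacts at the ends of $I_b$.) By \eqref{eq:uniform} and
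\eqref{eq:sign}, its conditional mean is, up to $o(1)$ in $L^1$,
$$
  \sum_\pm\frac{u\pm\sqrt{E_0}}{2u}\ \psi\big|_{\xi=\pm\sqrt{E_0}}=0 ,
$$
because $(u+\xi)\psi$ is odd.

Good contacts do not overlap. The contribution of every earlier contact, at any site,
is determined up to $o(1)$ by the conditioning used in \eqref{eq:uniform}. This is
because $\psi$ involves the internal variables of no clock but its own. So
$\bE[\zeta_\alpha\zeta_{\alpha'}]=o(1)$ for $\alpha\ne\alpha'$. By \eqref{eq:flux},
$$
  \bE\Big(\sum_\alpha\zeta_\alpha\Big)^2\le\sup|\psi|^2\,\frac{CNt}h+o(1).
$$
The sum equals $Z^-_t(\psi)$ outside an event of probability at most $CNt/(hn)+o(1)$.
Letting $n\to\infty$ proves (ii).
\end{proof}

\section{Reduction to a finite ring}\label{sec:finite}

It remains to prove Lemma \ref{lem:finite}. The usual bounds on the speed of
propagation depend on $V''$, and so they are not uniform in our parameters. We use
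instead that a bond which stays in $I_f$ transmits no force.

\begin{proof}[Proof of Lemma \ref{lem:finite}]
Sample a configuration on $\bZ$, and run the ring dynamics on the sites
$-n/2<i\le n/2$. Let $\phi_n=t^{-1}\int_0^t\phi\,ds$ for this dynamics. It is a local
function, and $\|\phi_n\|_4\le L$. We first show that, for large $n$,
\begin{equation}\label{eq:cut}
  \bP(\phi_n\ne\phi_{2n})\le Cn^{-8}.
\end{equation}

By stationarity and Markov's inequality, with probability at least $1-Cn^{-9}$ every
particle of both rings satisfies $\int_0^te^{\beta p_i^2/4}ds\le n^{10}$. By Jensen's
inequality, a particle then moves by at most $s\sqrt{(4/\beta)\log(n^{10}/s)}$ in any
time interval of length $s$. This is at most $|I_f|/20$ for $s=s_n=c/\sqrt{\log n}$.

Let $l=\lceil t/s_n\rceil+1$. Call a block of $2l+1$ consecutive bonds \emph{quiet} if
initially they all lie in the middle half of $I_f$, and their particles have speed at
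most $|I_f|/(20t)$. Consider an inner bond of a quiet block. Until it or one of its
two neighbours leaves $I_f$, its particles move freely, and its length changes by at
most $|I_f|/10$. During a further time $s_n$ its length changes by at most $|I_f|/10$.
Hence, before time $t$, it can leave $I_f$ only a time $s_n$ or more after one of its
neighbours has left. By induction from the ends of the block, the central bond stays
in $I_f$ up to time $t$, in both rings.

A given block is quiet with probability at least $e^{-C\sqrt{\log n}}$, uniformly in
the parameters of $V$. Disjoint blocks are independent. So with probability at least
$1-Cn^{-9}$ there is a quiet block in each of $(-n/2,-n/4)$ and $(n/4,n/2)$. The
particles between the two central bonds then obey the same closed equations, with the
same initial data, in both rings. This proves \eqref{eq:cut}.

By H\"older's inequality, $\|\phi_n-\phi_{2n}\|_2\le CLn^{-2}$. Using
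\eqref{eq:range} and summing over powers of $2$, we get
$$
  \limsup_{n\to\infty}\|\phi_n\|\le\|\phi_{N/4}\|+CL/N .
$$
On the ring of $N$ sites, the sum of the $N$ shifts of $\phi_{N/4}$ has variance
$N\|\phi_{N/4}\|^2$. In $L^2$ it differs by at most $CL/N$ from the sum of the shifts
of $\phi_N$, which is $\sqrt NX_{N,t}(\phi)$. Hence
\begin{equation}\label{eq:ringbound}
  \limsup_{n\to\infty}\|\phi_n\|\le\big(\bE^\omega X_{N,t}(\phi)^2\big)^{1/2}+CL/N .
\end{equation}

Finally we show that $\dist(\phi,\cA\sD)\le\limsup_n\|\phi_n\|$. Here $V$ is fixed,
and constants may depend on it. By \eqref{eq:range} and \eqref{eq:ringbound}, both
sides are continuous in the $L^4$ norm on functions of a fixed window. So we may assume
that $\phi\in\sD$. Put $f_n=\int_0^t(1-s/t)\,\phi\,ds$ for the dynamics on the ring of
$n$ sites, and let $\cA^{(n)}$ be the generator of this dynamics. Then
$$
  \cA^{(n)}f_n=\phi_n-\phi .
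$$
Since $V''$ is bounded, the linearized equations have bounded nearest-neighbour
coefficients. The derivative of $f_n$ with respect to a variable at distance $d$ from
the window of $\phi$ is therefore at most $C^{d+1}/d!$. The operators $\cA$ and
$\cA^{(n)}$ differ only at the two ends of the ring, so
$\|(\cA-\cA^{(n)})f_n\|\to0$. Moreover $f_n$ is smooth, local and bounded with its
first derivatives, and $V'$ grows at most linearly. Smooth cutoffs then give
$\cA f_n\in\overline{\cA\sD}$. This proves the inequality, and with
\eqref{eq:ringbound} it proves the lemma.
\end{proof}

\end{document}
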